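\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\m}{\mathbf m}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fL}{\mathfrak L}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\CY}{\mathtt{CY}}
\newcommand{\con}{\mathrm{con}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ch}{\operatorname{ch}}
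\newcommand{\val}{\operatorname{val}}

\title{Universal Curve Counting in Calabi--Yau Manifolds\\ of Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Karpov and Thimm found a spanning set for the connected part of Pardon's ring of Calabi--Yau $4$-folds in nonnegative degrees, and deduced the Gromov--Witten/Pandharipande--Thomas correspondence from it. We compute this group exactly, in every dimension $n\geq4$ and in all degrees at least $-2$. It vanishes in odd degrees. Its dual has a basis of Gromov--Witten classes, indexed by decorated trees and by a short list of graphs of genus one and two, and the trees are counted by a closed generating function.

It follows that every curve enumeration theory in Pardon's sense is given, on projective Calabi--Yau $n$-folds, by a universal formula in Gromov--Witten invariants of genus zero and one. For $n=4$, the generators of Karpov and Thimm form a basis, and stable pair theory in families has a Gromov--Witten expansion in charge $-1$ as well.
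\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Curve Counting on CY Manifolds}

\subsubsection{}
Let $X$ be a projective Calabi--Yau (CY) manifold of dimension $n\geq4$. Stable maps of genus $g$ to $X$ have virtual dimension $(n-3)(1-g)$, so Gromov--Witten (GW) invariants in nonzero curve classes occur only in genus zero and one.

For $n=4$, Klemm and Pandharipande \cite{KP} rewrote these invariants in terms of elliptic curves, families of rational curves, and pairs of rational curves that meet. Cao, Maulik, and Toda \cite{CMT} conjectured a formula for Pandharipande--Thomas (PT) invariants in the same terms. Karpov and Thimm \cite{KT} recently proved it, with a correction for divisor insertions.

The picture becomes more complicated as $n$ grows. For $n=5$, Pandharipande and Zinger \cite{PZ} use thirteen kinds of counts of chains of rational curves. They also observe that from $n=6$ on, embedded rational curves degenerate to multiple covers even in generic geometries.

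\subsubsection{}\label{thm:application}
One may ask which numbers are needed in dimension $n$, and whether another way of counting curves could see something that stable maps miss. We answer this for curve enumeration theories in the sense of Pardon, recalled below. Given such a theory $\Theta$ and classes $\gamma_1,\dots,\gamma_l\in H^*(X;\Q)$, collect its primary invariants in the series
\[
 Z_\Theta(X)=\sum_{\beta\geq0}\ \sum_{I\subseteq\{1,\dots,l\}}
 \big\langle\Theta,(X,\beta;\gamma_I)\big\rangle\,Q^\beta s^I .
\]
Here $s_j$ is a graded variable of degree $2-\deg\gamma_j$ with $s_j^2=0$.

\begin{theorem}
For each $n\geq4$ there are GW graph classes $x_1,x_2,\dots$ of genus zero or one with the following property. For every curve enumeration theory $\Theta$ of CY $n$-folds, there is a power series $F_\Theta\in\Q[[u_1,u_2,\dots]]$ such that
\[
 Z_\Theta(X)=F_\Theta\big(Z_{x_1}(X),Z_{x_2}(X),\dots\big)
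\]
for all projective CY $n$-folds $X$ and all insertions.
\end{theorem}

Graph classes are defined in \S\ref{sec:graphs}. Their values on $X$ are polynomials in its descendent GW invariants.

\subsection{Pardon's Framework}

\subsubsection{}
All coefficients are rational. For a family $X\to B$ of possibly noncompact CY $n$-folds, let $\cZ(X/B)$ be the space of compact effective $1$-cycles in the fibers. Following Pardon \cite{Par}, one takes limits of bivariant groups over all families:
\[
 H^*_c(\cZ/\CY_n)=\varinjlim H_c^*(\cZ(X/B)/B),\qquad
 H_*^\BM(\cZ/\CY_n)=\varprojlim H_*^\BM(\cZ(X/B)/B).
\]
Elements of the first group are \emph{curve enumeration problems}. They include the classes $(X,\beta;\gamma_I)$ above, and they form a ring $\cH$ under disjoint union. Elements of the second group, its dual, are \emph{curve enumeration theories}. Pardon, building on the approach of Ionel and Parker \cite{IP}, showed that the relevant part of the ring for $3$-folds is freely generated by local curves.

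\subsubsection{}\label{thm:KT}
Let $\cZ_\con$ be the locus of nonzero cycles with connected support. The GW/PT correspondence for $4$-folds rests on the following result.

\begin{theorem}[{\cite[\S1.3]{KT}}]
The group $H^q_c(\cZ_\con/\CY_4)$ is spanned by classes $p_m$ if $q=2$, is zero if $q=1$, and is spanned by classes $r_m$, $e_m$, $\ell^\con_{d_1,d_2}$ if $q=0$.
\end{theorem}

These classes come from a rational curve, a one-parameter family of rational curves, an elliptic curve, and two rational curves that meet. The subscripts are multiplicities.

\subsection{Theorems \& Techniques}

\subsubsection{}\label{thm:main}
Our main result allows every dimension, replaces the spanning set by a basis, and adds the degrees $-1$ and $-2$. In \S\ref{sec:trees} we construct graded representations $\mathsf T_r$ of the symmetric groups $S_r$, independent of $n$, with
\begin{equation}\label{eq:hilbert}
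 \sum_{d\geq0}\dim\mathsf T_r^d\;t^d
 =\frac{(r+t)^{r-2}}{(1-t)^{r-1}}\prod_{k\geq1}\frac1{(1-t^k)^{r+1}} .
\end{equation}
For a multiset $\m=[m_1,\dots,m_r]$, let $\Aut\m\subseteq S_r$ be the stabilizer of $(m_1,\dots,m_r)$.

\begin{theorem}
Let $n\geq4$ and $q\geq-2$. If $q$ is odd, then $H^\BM_q(\cZ_\con/\CY_n)=0$. If $q$ is even, every element of this group is a unique, possibly infinite, linear combination of the following GW graph classes.
\begin{enumerate}
\item[(a)] For each multiset $\m$ of $r\geq1$ positive integers, decorated trees of genus zero with multiplicities $\m$, indexed by a basis of
\[
 \big(\mathsf T_r^{\,n-2-r-q/2}\big)^{\Aut\m}.
\]
\item[(b)] If $q=0$, a vertex of genus one, with any multiplicity.
\item[(c)] If $q=-2$, each of the following, with any multiplicities: a vertex of genus one decorated by $\pi_*c_2(T_X)$; a vertex of genus zero with a loop; a vertex of genus one joined to a vertex of genus zero; and, only when $n=4$, a vertex of genus two.
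\end{enumerate}
\end{theorem}

We also show that $\cH$ is the free graded commutative algebra on $H_c^*(\cZ_\con/\CY_n)$, in all degrees (Proposition~\ref{prop:free}).

\begin{remark}
We do not compute the groups for $q<-2$. They play no role for a single projective CY manifold, but they do for families. We also do not compute the coefficients of particular theories in our basis.
\end{remark}

\subsubsection{}
The proof follows the strategy of \cite{Par,KT}: regularize, estimate dimensions, and study the strata that remain. For general $n$, these include all trees of rational curves, with points where many branches meet, and we need their homology in arbitrarily high degree. Two ingredients make this possible.

The first identifies Pardon's group of a stratum, in every degree, with the cohomology of a stack of vector bundles with tangent data (Theorem~\ref{thm:stratum}). It extends the normal data and plumbing arguments of \cite[\S\S6--7]{KT}.

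The second assembles the strata. Individually they have odd cohomology, coming from the spaces $M_{0,k}$. We compare their union with a projective variety of configurations of coordinate lines in $(\PP^1)^r$. Choosing a root decomposes this variety into affine bundles over products of lines, so the odd classes cancel. These configurations occur in the Hilbert scheme studied by Cartwright and Sturmfels \cite{CS}. The same enumeration by trees governs the homology of groups of symmetric automorphisms and of spaces of cacti \cite{JMM,Gri}.

\subsubsection{Plan of the Paper}
In \S\ref{sec:background} we state the results taken from \cite{Par,KT}. In \S\ref{sec:regular} we discard most strata and prove Poincar\'e duality on the others. In \S\ref{sec:linear} we compute the group of one stratum, and in \S\ref{sec:trees} that of the genus zero locus. Theorem~\ref{thm:main} is proved in \S\ref{sec:generators}, and the applications are in \S\ref{sec:applications}.

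\section{Background}\label{sec:background}

\subsection{Pardon Groups}

\subsubsection{}
Fix $n\geq4$. A \emph{family} over a finite simplicial complex $B$ is a separated holomorphic submersion of relative dimension $n$, with a relative volume form, over a neighborhood of $B$ in its complexification $B_\C$. This neighborhood may be taken Stein. We write $T_X$ and $\Omega_X$ for the relative tangent and cotangent bundles. For $\pi:Y\to B$, put
\[
 H_c^*(Y/B)=H_c^*(Y,\pi^*\omega_B),\qquad H^\BM_*(Y/B)=H^{-*}(Y,\pi^!\Q),
\]
where $\omega_B$ is the dualizing complex. Pardon's limits run over inclusions of bases and open embeddings of families, and may be taken over a directed system \cite[\S3.1]{KT}.

A \emph{locus} $Y$ is a choice of locally closed, analytically constructible subsets $Y(X/B)\subseteq\cZ(X/B)$, where membership depends only on the germ of the fiber along the cycle. We abbreviate its limit groups to $H_c^*(Y)$ and $H^\BM_*(Y)$. A closed locus $C\subseteq Y$ with complement $U$ gives an exact sequence
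\begin{equation}\label{eq:les}
 \cdots\to H_q^\BM(C)\to H_q^\BM(Y)\to H_q^\BM(U)\to H^\BM_{q-1}(C)\to\cdots .
\end{equation}

\subsubsection{}\label{sec:basechange}
Let $\phi:W\to B$ map each simplex analytically into a simplex. A class over $\phi^*X$ and its pushforward have the same image in $H_c^*(Y)$. The same holds for the colimit $\varinjlim H_*(Y(X/B))$ of ordinary homology groups.

For simplicial $\phi$, this follows by pulling $X$ back to the mapping cylinder. In general, let $P\subseteq W\times B$ be the union of the products $\sigma\times\sigma'$, where $\sigma'$ is the smallest simplex containing $\phi(\sigma)$. Pull $X$ back to $P\times[0,1]$ along $(w,b,t)\mapsto(1-t)\phi(w)+tb$, and slide the class along $(w,\phi(w),t)$. This reduces the claim to the two projections from $P$.

\subsubsection{}
The \emph{profile} of a cycle $\sum m_iC_i$, with the $C_i$ distinct and irreducible, is the multiset $\m=[m_1,\dots,m_r]$. Order profiles first by $|\m|=\sum m_i$, then by decreasing length, then arbitrarily. Let $\cZ_\m$ be the locus of connected cycles of profile $\m$. Let $\cZ_{\m,h}$ be the part on which the geometric genera of the $C_i$ add up to $h$.

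We use four results. The first three involve neither the dimension nor the volume form, and the fourth is proved in \cite{KT} for all $n\geq3$.
\begin{enumerate}
\item[(P1)] \emph{Semicontinuity} \cite[Def.~2.1, Lemma~6.2]{Par}, \cite[\S5.1]{KT}. Initial segments of profiles define open loci. The cycles of $\cZ_\m$ near $\sum m_iC_i$ have the form $\sum m_iC_i'$ with $C_i'$ near $C_i$. Their value of $h$ is at least as large, and equality holds exactly for small deformations of the normalization map.

\item[(P2)] \emph{Graph trick} \cite[Lemma~5.14]{Par}. Let a class in $H_c^*(Y(X/B)/B)$ be supported on a compact subanalytic set $K$. Choose a continuous subanalytic map from $Y(X/B)$ to the interior of a cube $I^N$ which is injective on $K$. Multiplying by the Thom class of its graph gives a class over $B\times I^N$ with the same image in $H_c^*(Y)$. It is supported on the graph over $K$, which injects into the base.

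\item[(P3)] \emph{Virtual classes} \cite{BF}, \cite[App.~A]{Par}. A relative perfect obstruction theory of rank $d$ for a morphism $p$ of analytic stacks gives a map $\Q[2d]\to p^!\Q$. It is compatible with base change, and gives the complex orientation in the unobstructed case.

\item[(P4)] \emph{Regluing} \cite[Prop.~5.10]{Par}, \cite[\S\S2.2, 2.3, 4.3, 4.5]{KT}. Let $K\subseteq\cZ(X/B)$ be compact, subanalytic, and injective over $B$. After subdividing $B$ and shrinking $X$ around the curves of $K$, there is a vector space $J$ of divergence-free vector fields on punctured neighborhoods of relative divisors. It surjects onto $H^1(Z,T_X|_Z)$ for the reduced support $Z$ of every cycle of $K$. Regluing by the flows in a finite-dimensional subspace of $J$ extends $X$, after further shrinking, to a family over $B\times D$. Here $D$ is a neighborhood of $0$ in that subspace, the family is holomorphic in $D$, and its Kodaira--Spencer map is the given one.
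\end{enumerate}

\subsection{GW Graph Classes}\label{sec:graphs}

Let $\Gamma$ be a connected graph whose vertices have genera $g_v\geq0$ and multiplicities $m_v\geq1$. Let $\Mbar_\Gamma(X/B)$ parametrize nonconstant connected stable maps $f_v:C_v\to X_b$ of genus $g_v$, marked by the half-edges at $v$, which agree along the edges. Its relative virtual dimension is $(n-3)(1-g(\Gamma))-|E(\Gamma)|$. The map
\[
 \rho:\Mbar_\Gamma(X/B)\to\cZ_\con(X/B),\qquad (f_v)\mapsto\sum_v m_v\,f_{v*}[C_v],
\]
is proper, because the support maps and addition of cycles are \cite[\S\S3.1--3.2]{KT}.

A \emph{decoration} $\alpha$ is a monomial in classes of two kinds. The first are the cotangent classes at half-edges, pulled back from the spaces with one marking. The second are the classes $\pi_{v*}P$, where $\pi_v$ is the universal curve over the unmarked space at $v$, and $P$ is a polynomial in $c_1(\omega_{\pi_v})$ and the Chern classes of $T_X$.

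\begin{definition}
The \emph{GW graph class} of $(\Gamma,\alpha)$ is $\rho_*(\alpha\cap[\Mbar_\Gamma]^\vir)\in H_*^\BM(\cZ_\con)$.
\end{definition}

\section{Regular Cycles \& Dimension Estimates}\label{sec:regular}

\subsection{Finite-Dimensional Regularization}

\subsubsection{}\label{prop:reg}
Consider a family over $B\times D$ which is holomorphic in $D$. A cycle with reduced support $Z$ is \emph{regular} if the Kodaira--Spencer map $T_D\to H^1(Z,T_X|_Z)$ is surjective. The following extends \cite[\S4.5]{KT} from smooth rational curves to all cycles of a fixed profile.

\begin{proposition}
Let $K\subseteq\cZ_\m(X/B)$ be compact, subanalytic, and injective over $B$. After shrinking, $X$ extends over some $B\times D$ so that a neighborhood of $K$ in $\cZ_\m$ consists of regular cycles.
\end{proposition}

\begin{proof}
We first show that regularity is open in $\cZ_\m$. Let $S$ be a small open subset of this space over the complexified base, and let $\pi:\mathcal U\to S$ be the reduced universal support. By (P1), near a smooth point of a given support all nearby supports are single graphs, so $\pi$ is a submersion there. A fiber of $\pi$ therefore differs from its reduction $Z$ at finitely many points, which does not affect $H^1$.

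The fibers have dimension one, so the coherent sheaf $R^1\pi_*T_X$ commutes with base change and has fibers $H^1(Z,T_X|_Z)$. The Kodaira--Spencer maps are the fibers of a homomorphism $T_D\otimes\cO_S\to R^1\pi_*T_X$. Nakayama's lemma gives openness.

By (P4), each point of $K$ is regularized by a finite-dimensional subspace of $J$. By openness and compactness, the sum of finitely many of these subspaces works.
\end{proof}

\subsubsection{}\label{sec:unobstructed}
Let $\mathfrak F$ be a smooth stack carrying a flat family of reduced curves $Z'$. Consider the finite maps $Z'\to X$ which are birational onto the support $Z$ of a regular cycle. The map $H^1(Z,T_X)\to H^1(Z',T_X)$ is surjective, so $T_D$ surjects onto the obstruction space. At such maps, the space of maps is a submersion over $B$, with fibers of dimension
\begin{equation}\label{eq:dim}
 \dim D+\dim\mathfrak F+n\chi(\cO_{Z'}).
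\end{equation}

\subsection{Types of Cycles}

\subsubsection{}
A reduced curve is \emph{seminormal} if each singular point $p$ looks like the coordinate axes in $\C^{k_p}$. The \emph{type} $\tau$ of a connected cycle with seminormal support records the genera and multiplicities of the normalized components, and the pattern in which they are glued. Let $\cZ_\tau$ be the locus of such cycles. Let $\fM_\tau$ be the smooth connected stack of abstract curves of type $\tau$.

If $g$ is the arithmetic genus, then $1-g=\sum_v(1-g_v)-\sum_p(k_p-1)$. Also $\dim\fM_\tau=\sum_v(3g_v-3)+\sum_pk_p$. Hence the \emph{index} of $\tau$ is
\begin{equation}\label{eq:index}
 \nu(\tau):=\dim\fM_\tau+n(1-g)=(n-3)(1-g)-\sum_p(2k_p-3).
\end{equation}

\subsubsection{}\label{lem:types}
\begin{lemma}
The cycles with seminormal support are open in $\cZ_{\m,h}$. Near a cycle of type $\tau$, every cycle of $\cZ_{\m,h}$ has arithmetic genus at most that of $\tau$. It either has larger index or is a nearby embedding of a curve of type $\tau$.
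\end{lemma}

\begin{proof}
By (P1), we are deforming the normalization map. At a singular point, its $k$ branches are smooth and have independent tangent vectors $e_1,\dots,e_k$. After deformation they are still smooth, with independent tangents wherever they meet. They cannot form a loop, since following one would give a relation $\sum t_i(e_i+o(1))=0$ with some $t_i\neq0$.

So the new singular points satisfy $\sum(k_{p'}-1)\leq k-1$, which bounds the arithmetic genus. A point $p'$ contributes $1-(n-1)(k_{p'}-1)$ to the index when the normalization is fixed. The total therefore increases unless all $k$ branches still pass through one point.
\end{proof}

In particular, $\cZ_\tau$ is locally closed and is homeomorphic to the space of embeddings of curves of type $\tau$. By (P3), it has a virtual class in $H^\BM_{2\nu(\tau)}(\cZ_\tau)$.

\subsection{The Cohomological Range}

\subsubsection{}\label{prop:negligible}
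Call a connected cycle \emph{negligible} if its support is not seminormal or has index at most $-2$.

\begin{proposition}
If a locus $Y\subseteq\cZ_\m$ consists of negligible cycles, then $H_c^q(Y)$ and $H_q^\BM(Y)$ vanish for $q>-4$.
\end{proposition}

\begin{proof}
By (P2) and Proposition~\ref{prop:reg}, any class in $H^q_c(Y)$ comes from an open set $S$ of regular cycles over some $B\times D$. It suffices to show that the fibers of $S\to B$ have complex dimension at most $\dim D-2$. Then over an open simplex $\sigma$ the relevant group is $H_c^{q+\dim\sigma+2\dim D}(S|_\sigma)$, which vanishes for $q>-4$.

For seminormal supports, the bound is \eqref{eq:dim}. Suppose that $Z$ is not seminormal, and let $\tau$ be the type of its seminormalization. The seminormalization map is bijective but is not an embedding, so it kills a nonzero tangent vector at some point. It therefore factors through the curve $Z'$ whose structure sheaf is the kernel of this derivation. This lowers $\chi$ by one.

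The choice of tangent direction has one parameter if the point is smooth, and $k-1$ parameters at a point with $k$ branches. By \eqref{eq:dim} and \eqref{eq:index}, the dimension of such cycles, less $\dim D$, is at most
\[
 \nu(\tau)+1-n\leq-2\qquad\text{or}\qquad \nu(\tau)+k-1-n\leq-k-1,
\]
respectively. There are only countably many types, so the bound follows.
\end{proof}

\subsubsection{}
By \eqref{eq:index}, every connected cycle which is not negligible lies in one of these loci.
\begin{equation}\label{eq:table}
\begin{array}{c|l|c}
 \text{locus}&\text{support}&\text{index}\\ \hline
 R_\m&\text{any curve of arithmetic genus zero}&\leq n-3\\
 E_m&\text{smooth of genus one}&0\\
 N_m&\text{irreducible rational with one node}&-1\\
 E_{a,b}&\text{smooth curves of genus one and zero joined at a node}&-1\\
 F_m&\text{smooth of genus two, only for }n=4&-1
\end{array}
\end{equation}

\subsection{Poincar\'e Duality}

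\subsubsection{}\label{prop:PD}
\begin{proposition}
For a type $\tau$ of index $\nu$, cap product with the virtual class is an isomorphism
\[
 H_c^{2\nu-j}(\cZ_\tau)\xrightarrow{\ \sim\ }\varinjlim_{X\to B}H_j(\cZ_\tau(X/B)).
\]
\end{proposition}

\begin{proof}
Let $O\subseteq\cZ_\tau(X/B)$ be open, with compact subanalytic closure. Apply (P2) to $\overline O$ and regularize along its graph. This gives an open set $S\subseteq\cZ_\tau$ of regular cycles over some $B'\times D$, and a commutative square
\[
\begin{array}{ccc}
 H_c^{2\nu-j}(O/B)&\longrightarrow&H_c^{2\nu-j}(S/B'\times D)\\
 \downarrow&&\downarrow\\
 H_j(O)&\longrightarrow&H_j(S).
\end{array}
\]
The horizontal maps do not change images in the colimits. By \S\ref{sec:unobstructed}, $S\to B'$ is a submersion of the expected dimension, so the right vertical map is an isomorphism. Every class in either colimit comes from some $O$, and a class that dies in the colimit dies on a larger such set. The claim follows.
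\end{proof}

\section{Linear Data}\label{sec:linear}

Throughout this section, $\tau$ is a type with all $k_p<n$. By \eqref{eq:index}, this holds whenever $\nu(\tau)\geq-1$.

\subsection{Germs \& Their Tangent Data}

\subsubsection{}
\begin{definition}
A \emph{linear datum} on a curve $Z$ of type $\tau$ is a rank $n$ bundle $V$ with trivialized determinant, together with a surjection $V^\vee\to\Omega_Z$. Let $\fL_\tau$ be the stack of curves of type $\tau$ with a linear datum. Let $\fB_\tau$ be the stack obtained by omitting the surjection.
\end{definition}

A \emph{germ} over a finite complex $W$ is a family $X\to W$ with an embedded family $Z$ of curves of type $\tau$, up to shrinking $X$. It has the linear datum $V=T_X|_Z$. Two germs are \emph{concordant} if they are the ends of a germ over $W\times[0,1]$. All constructions below are relative to a Stein neighborhood of $W$ in $W_\C$.

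\subsubsection{}\label{lem:local}
\begin{lemma}
Fix a linear datum on a family $Z\to W$. Let $Y$ be a Stein open subset of the smooth locus of $Z$, or a small Stein neighborhood of its singular locus $P$. Then the datum on $Y$ is induced by a CY germ along $Y$. Any two such germs are related by a volume preserving isomorphism which is the identity on $Y$ and on $V$.
\end{lemma}

\begin{proof}
\textit{Step 1: A model.}
In the first case, let $N=V/T_Z$. Since $Y$ is Stein, $V\cong T_Z\oplus N$, and the total space of $N$ induces the datum.

In the second case, let $L\subset V|_P$ be the sum of the tangent lines to the branches. Identify each branch with a neighborhood of zero in its tangent line. This embeds $Y$ in the total space $M$ of $L\oplus(V|_P/L)$ over $P$. A splitting of $V|_P$ gives an isomorphism $V^\vee|_P\cong\Omega_M|_P$. The map
\[
 \Omega_M|_Y\longrightarrow\Omega_Y\times_{\Omega_Y|_P}\Omega_M|_P
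\]
is surjective. By Cartan's Theorem B, the isomorphism therefore extends to a map $V^\vee\to\Omega_M|_Y$ over $\Omega_Y$. This is an isomorphism near $P$.

In both cases the model is the total space of a vector bundle of rank $e\geq1$, with $Y$ contained in the zero section. In the second case the base of this bundle is $L$, and we use $k_p<n$. Extend the trivialization of $\det V$ to a volume form $\Omega_0$ which is invariant under fiberwise translation.

\medskip\noindent\textit{Step 2: Uniqueness without volume forms.}
Let $X$ be another germ inducing the datum. By Siu's theorem \cite{Siu}, we may assume that $X$ and the model are Stein. Embed the model in $\C^l\times W_\C$, and choose a fiberwise holomorphic retraction of a neighborhood onto it \cite{DG}.

Extend the map $Y\to\C^l$ to $X$. Along $Y$, its differential differs from the one prescribed by $V$ by $l$ sections of $\ker(\Omega_X|_Y\to\Omega_Y)$. This kernel is the image of the ideal of $Y$ under $d$. By Theorem B, we can correct the differential by adding functions that vanish on $Y$. Composing with the retraction gives an isomorphism of germs which is the identity on $Y$ and on $V$.

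\medskip\noindent\textit{Step 3: Volume forms.}
The volume form of $X$ has now become $f\Omega_0$, with $f|_Y=1$. Write $\eta$ for the fiber coordinate, and define $\varrho$ near $Y$ by
\[
 \varrho(y,\eta)^e=e\int_0^1f(y,s\eta)\,s^{e-1}\,ds,\qquad \varrho|_Y=1 .
\]
The map $(y,\eta)\mapsto(y,\varrho\eta)$ has Jacobian $\varrho^e+\frac1e\,\eta\cdot\partial_\eta(\varrho^e)=f$. It fixes $Y$, and its differential along $Y$ is the identity.
\end{proof}

\subsubsection{}\label{prop:germs}
\begin{proposition}
Let $W\subseteq W'$ be finite complexes, with $W$ possibly empty. Let $X$ be a germ over $W$, and suppose that its curve and linear datum have been extended over $W'$. Then there is a germ over $W'$ whose map to $\fL_\tau$ is homotopic to this extension, and whose restriction to $W$ is concordant to $X$.
\end{proposition}

\begin{proof}
Suppose that the curves are smooth. Take the total space of $N=V/T_Z$. Scaling the extension class of $V$ gives the homotopy. Deformation to the normal cone gives the concordance, with the volume form divided by $t^{n-1}$.

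Otherwise, every component contains a singular point. Cover the family of curves over $W'$ by a small neighborhood $Y_1$ of the singular locus and by the smooth locus $Y_2$. Both are Stein, the second because it is the complement of a relatively ample divisor in the normalization. Apply Lemma~\ref{lem:local} on $Y_1$, on $Y_2$, and on their intersection, and glue. After shrinking the pieces as in \cite[\S2.2]{KT}, the result is separated. It is a germ with the given linear datum.

By the same lemma, $X$ is glued from the same two pieces over $W$. The two gluing maps differ by a volume preserving automorphism $\varphi$ of the germ of the total space of $N$ over $Y_1\cap Y_2$. It is the identity to first order along the zero section.

Let $\mu_t$ scale the fibers of $N$ by $t$. As in \cite[\S7.2]{KT}, the maps $\mu_t^{-1}\varphi\mu_t$ preserve volume and extend holomorphically to $t=0$, where they equal the identity. After shrinking the overlap to relatively compact annuli, they are defined on one neighborhood for all $t$ near $[0,1]$. Regluing by them gives the concordance.
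\end{proof}

\subsection{The Group of a Stratum}

\subsubsection{}\label{lem:connectivity}
\begin{lemma}
The stack $\fL_\tau$ is smooth. Let $k$ be the maximum of $2$ and the $k_p$. Then $H^j(\fB_\tau)\to H^j(\fL_\tau)$ is bijective for $j\leq2(n-k)$ and injective for $j=2(n-k)+1$.
\end{lemma}

\begin{proof}
Modulo torsion, $\Omega_Z$ is the direct image of the cotangent bundle of the normalization. So a linear datum is built in three steps.
\begin{enumerate}
\item On each normalized component $C_v$, choose a bundle $N_v$ with $\det N_v\cong\Omega_{C_v}$, and an extension $V_v$ of $N_v$ by $T_{C_v}$.
\item Glue the fibers of the $V_v$ at the singular points, preserving volume, so that the tangent lines are independent.
\item Lift the resulting map from $\Omega_Z/\mathrm{torsion}$ to $\Omega_Z$.
\end{enumerate}
Each step is smooth, and the last is an affine bundle.

Compatible holomorphic structures on the underlying smooth bundles form an affine space. As in \cite{AB}, the homotopy fiber of $\fL_\tau\to\fB_\tau$ is therefore the space of continuous injections $T_{C_v}\to V_v$ with independent images at the singular points. Nowhere zero sections of a rank $n$ bundle over a surface, with any prescribed values at finitely many points, form a $(2n-4)$-connected space. The values at $p$ range over the space of $k_p$-frames in $\C^n$, which is $2(n-k_p)$-connected. So the homotopy fiber is $2(n-k)$-connected.
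\end{proof}

\subsubsection{}\label{thm:stratum}
\begin{theorem}
For every $j$, pullback and cap product with the virtual class give an isomorphism
\[
 H^j(\fL_\tau)\xrightarrow{\ \sim\ }H^\BM_{2\nu(\tau)-j}(\cZ_\tau).
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:PD}, we must show that $\varinjlim H_j(\cZ_\tau(X/B))\to H_j(\fL_\tau)$ is bijective.

The homology of a holomorphic submersion over a simplicial complex is computed by analytic simplices lying over simplices. This follows from subdivision and straight line homotopies in charts, as for smooth chains. Apply it to the nerve of an atlas of the smooth stack $\fL_\tau$. It shows that every class in $H_j(\fL_\tau)$ comes from a simplexwise analytic map from a finite complex. It also shows that a class on such a complex which dies in $\fL_\tau$ dies on a larger complex to which the map extends.

Proposition~\ref{prop:germs} with $W=\varnothing$ now gives surjectivity.

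For injectivity, represent a class on a set $S$ of regular cycles, as in \S\ref{prop:PD}. Write it as the image of some $a\in H_j(W)$ under a simplexwise analytic map $W\to S$. By \S\ref{sec:basechange}, it is also the image of $a$ under the tautological section of the pulled back germ over $W$. If it dies in $\fL_\tau$, the linear datum extends to a complex $W'$ in which $a$ dies. Glue the germ over $W'$ from Proposition~\ref{prop:germs} to the concordance. The class dies in the resulting family.
\end{proof}

\subsubsection{}\label{cor:stratum}
\begin{corollary}
Let $\tau$ be any type, of index $\nu$. The map $H^{2\nu-q}(\fB_\tau)\to H^\BM_q(\cZ_\tau)$ is bijective for $q\geq-2$ and injective for $q=-3$.
\end{corollary}

\begin{proof}
If $\nu\leq-2$, both sides vanish, by Proposition~\ref{prop:negligible}. Otherwise all $k_p<n$, and \eqref{eq:index} gives $2\nu+2\leq2(n-k)$. Apply Lemma~\ref{lem:connectivity} and Theorem~\ref{thm:stratum}.
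\end{proof}

\section{The Genus Zero Locus}\label{sec:trees}

\subsection{Configurations of Coordinate Lines}

\subsubsection{}\label{sec:axes}
Consider the connected curves $L_1\cup\dots\cup L_r\subseteq(\PP^1)^r$ in which $L_i$ is a line parallel to the $i$th factor. Only $L_i$ changes the $i$th coordinate, so such a curve has no loops. It is therefore seminormal of genus zero. Conversely, a reduced connected curve of genus zero with $r$ parametrized components has a unique embedding of this form, given by its retractions onto the components.

Let $A_r$ be the set of these curves in the Hilbert scheme. For a tree $\Gamma$ on $\{1,\dots,r\}$, let $A_\Gamma\subseteq A_r$ be the subset on which $L_i$ meets $L_j$ for every edge $ij$. These subsets cover $A_r$.

Let $\widetilde A_\Gamma$ be the product, over the vertices, of the spaces of genus zero stable maps of degree one to $\PP^1$, marked by the half-edges. Gluing along the edges gives a family of nodal curves mapping to $(\PP^1)^r$. On each fiber, the derived direct image of the structure sheaf is the structure sheaf of the image. So the images form a flat family, and we obtain a morphism from $\widetilde A_\Gamma$ onto $A_\Gamma$.

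Thus $A_\Gamma$ and $A_r$ are closed, and we give them their reduced structures. The positions of the intersection points give a homeomorphism
\[
 A_\Gamma\cong\prod_v(\PP^1)^{\val(v)}.
\]
The group $G=\mathrm{PGL}_2^r$ acts, and $[A_r/G]$ has dimension $-r-2$. We grade its Borel--Moore homology by complex codimension.

\subsubsection{}\label{lem:paving}
\begin{lemma}
The group $H^\BM_*([A_r/G])$ vanishes in odd real degrees, and is spanned by the images of the groups $H_G^*(A_\Gamma)$. Its Hilbert series is $(r+t)^{r-2}/(1-t)^r$.
\end{lemma}

\begin{proof}
For $r=1$ this is $H^*(B\mathrm{PGL}_2)$. Assume that $r\geq2$, and take vertex $1$ as the root.

In a curve of $A_r$, there is a unique shortest chain of components from $L_j$ to $L_1$. Joining each $j\neq1$ to the next index in its chain defines the \emph{canonical tree} of the curve. Let $A_\Gamma^\circ$ be the set of curves with canonical tree $\Gamma$. It is the open subset of $A_\Gamma$ on which, for each $v\neq1$, no child of $v$ meets $L_v$ at the point where its parent does. Different children may meet $L_v$ at the same point.

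The canonical trees of the curves in $A_\Gamma\setminus A_\Gamma^\circ$ have a smaller sum of distances to the root than $\Gamma$. So the $A_\Gamma^\circ$ are the successive differences in a filtration of $A_r$ by closed $G$-stable subsets.

Forgetting the positions of the children of all $v\neq1$ makes $A_\Gamma^\circ$ an affine bundle over $(\PP^1)^{\val(1)}\times(\PP^1)^{r-1}$. Hence $H_G^*(A_\Gamma^\circ)$ is even, is a quotient of $H_G^*(A_\Gamma)$, and has Hilbert series
\[
 \frac{(1+t)^{\val(1)}}{1-t^2}\cdot\frac1{(1-t)^{r-1}}=\frac{(1+t)^{\val(1)-1}}{(1-t)^r}.
\]
The localization sequences break into short exact sequences by parity, which proves the first two claims. The Cayley--Pr\"ufer formula $\sum_\Gamma\prod_vy_v^{\val(v)-1}=(\sum_vy_v)^{r-2}$, with $y_1=1+t$ and all other $y_v=1$, gives the last.
\end{proof}

\subsection{Comparison with the Pardon Group}

\subsubsection{}\label{sec:LH}
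Let $\mathsf K_r$ be the polynomial ring on variables $a_{v,k}$ of degree $k-1$ and $b_k$ of degree $k$, for $1\leq v\leq r$ and $k\geq2$. Given a family of curves in $[A_r/G]$ with components $\pi_v$, and a bundle $V$ on it, interpret them as
\[
 a_{v,k}=\pi_{v*}\ch_k(V),\qquad b_k=\sum_v\pi_{v*}\big(c_1(\omega_{\pi_v})\ch_k(V)\big).
\]

\begin{definition}
Put $\mathsf T_r=H_*^\BM([A_r/G])\otimes\mathsf K_r$, with $S_r$ acting by relabeling.
\end{definition}

Lemma~\ref{lem:paving} gives the Hilbert series \eqref{eq:hilbert}.

Let $\tau$ be a type of genus zero whose components have been labeled. The homotopy fiber of $\fB_\tau\to\fM_\tau$ is the space of maps from a wedge of $r$ two-spheres to $BSU(n)$. Its cohomology is the polynomial ring on the K\"unneth components of $\ch_2,\dots,\ch_n$. Up to nonzero constants, these are the restrictions of the $a_{v,k}$ and $b_k$ with $k\leq n$. By Leray--Hirsch,
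\begin{equation}\label{eq:LH}
 H^*(\fM_\tau)\otimes\mathsf K_r\longrightarrow H^*(\fB_\tau)
\end{equation}
is an isomorphism in real degrees below $2n$.

\subsubsection{}\label{prop:genuszero}
\begin{proposition}
Let $\m$ have length $r$, and let $q\geq-2$. Then $H_q^\BM(R_\m)=0$ for odd $q$, and
\[
 H_q^\BM(R_\m)\cong\big(\mathsf T_r^{\,n-2-r-q/2}\big)^{\Aut\m}
\]
for even $q$. This group is spanned by the restrictions of the GW classes of decorated trees of genus zero with multiplicities $\m$.
\end{proposition}

Here the restriction of a graph class means the pushforward from the part of $\Mbar_\Gamma$ over $R_\m$. This part is open, see \S\ref{sec:support}.

\begin{proof}
\textit{Step 1: The comparison map.}
By (P1), $R_\m(X/B)$ is the space of embeddings of curves of $A_r$ into the fibers of $X$, modulo $G\rtimes\Aut\m$. The gluing points depend continuously on the cycle, because they are unique and $A_r$ is compact.

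Relative to $[A_r/(G\rtimes\Aut\m)]\times B$, this space has the perfect obstruction theory given by $R\Gamma(Z,T_X|_Z)$, of rank $n$. Virtual pullback and multiplication by $\mathsf K_r$ define
\begin{equation}\label{eq:compare}
 \big(H_*^\BM([A/G])\otimes\mathsf K_r\big)^{\Aut\m}\longrightarrow H_*^\BM(R_\m|_A)
\end{equation}
for every invariant locally closed $A\subseteq A_r$. These maps come from one map of sheaves, by (P3), so they commute with the localization sequences. For $A=A_r$, codimension $d$ is sent to degree $q=2(n-2-r-d)$.

\medskip\noindent\textit{Step 2: Bijectivity.}
Suppose that $A$ is the stratum of one type. By \eqref{eq:LH} and Corollary~\ref{cor:stratum}, the map \eqref{eq:compare} is bijective in degrees $q\geq-2$ and injective in degree $-3$. Only cohomological degrees at most $2\nu+3\leq2n-3$ are involved, so \eqref{eq:LH} applies.

By the five lemma, this property passes from a closed subset and its complement to their union. There are finitely many types, so it holds for $A_r$. Lemma~\ref{lem:paving} gives the vanishing in odd degrees.

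\medskip\noindent\textit{Step 3: Trees.}
Over $R_\m$, each map $f_v$ has one noncontracted component, which it embeds. This part of $\Mbar_\Gamma$ is the base change of the space of embeddings along
\[
 [\widetilde A_\Gamma/G]\longrightarrow[A_r/(G\rtimes\Aut\m)].
\]
The obstruction theories agree, by the description of direct images in \S\ref{sec:axes}. The decorations include all monomials in $\mathsf K_r$. They also include generators of $H_G^*(A_\Gamma)$, namely the cotangent classes and the $\pi_{v*}c_1(\omega_{\pi_v})^3$. Since $\widetilde A_\Gamma\to A_\Gamma$ has degree one, Lemma~\ref{lem:paving} shows that the resulting classes span.
\end{proof}

\section{Reduction to Generators}\label{sec:generators}

\subsection{The Connected Locus}

\subsubsection{}\label{sec:support}
Filter $\cZ_\con$ by open loci as follows. Take the profiles in increasing order. Within $\cZ_\m$, take $h\geq3$ first, and then $h=2,1,0$. Within $\cZ_{\m,h}$, take the loci of \eqref{eq:table} first, with $R_{[m]}$ before $N_m$, and then the remainder. By (P1) and Lemma~\ref{lem:types}, each initial union is open. Every piece not listed in \eqref{eq:table} is negligible. Every compact set of cycles lies in a finite initial union.

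Let $\Gamma$ have multiplicities $\m$. A cycle in the image of $\Mbar_\Gamma$ has total multiplicity at least $|\m|$, with equality only if each $f_{v*}[C_v]$ is reduced and irreducible. If two of these curves coincide, the profile is shorter than $\m$, and so comes later. Thus the graph class is supported on profiles at least $\m$. On $\cZ_\m$, it is supported where $h\leq\sum g_v$.

\subsubsection{}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each piece $Y$ and each $q\geq-2$, we exhibit classes that are supported on the union of $Y$ and the later pieces, and that restrict to a basis of $H_q^\BM(Y)$. Negligible pieces contribute nothing, by Proposition~\ref{prop:negligible}.

\medskip\noindent\textit{The pieces $R_\m$.}
Proposition~\ref{prop:genuszero} and \S\ref{sec:support} give the classes in (a).

\medskip\noindent\textit{The pieces $E_m$.}
The stack $\fB_\tau$ fibers over the stack of unpointed smooth curves of genus one, with homotopy fiber $\mathrm{Map}(T^2,BSU(n))$. The base fibers over $B\mathrm{SL}_2(\mathbb Z)$ with fiber $BT^2$, so it has $H^1=H^2=0$. The mapping space is simply connected, and its $H^2$ is spanned by $\pi_*c_2$.

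By Corollary~\ref{cor:stratum}, $H^\BM_q(E_m)$ has dimension $1,0,1$ for $q=0,-1,-2$, and vanishes for $q>0$. A genus one stable map over $E_m$ is an embedding. So the vertex of genus one, decorated by $1$ and by $\pi_*c_2(T_X)$, gives the required classes.

\medskip\noindent\textit{The pieces of index $-1$.}
Here $\fB_\tau$ is connected. By Corollary~\ref{cor:stratum}, the only nonzero group in our range is $H_{-2}^\BM\cong\Q$, spanned by the virtual class. For $E_{a,b}$ and $F_m$, this is the restriction of the corresponding graph class in (c).

For $N_m$, take the vertex with a loop. Over $R_{[m]}\cup N_m$, the underlying unmarked map is an immersion of $\PP^1$. So $\Mbar_\Gamma$ is there a disjoint union of two parts. One is a double cover of $N_m$. On the other, the two markings lie on a contracted component.

This second part is the universal curve, and its excess bundle is the normal bundle of the immersion. It contributes $\pi_*c_{n-1}(T_X-T_\pi)$ times the virtual class of the unmarked space. By \eqref{eq:LH} for $r=1$, this is the restriction of a combination of classes in (a) of profile $[m]$. Subtract that combination. What remains is supported on $N_m$ and later pieces, and restricts to twice the virtual class of $N_m$.

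\medskip\noindent\textit{Conclusion.}
Every class of degree at least $-2$ on a piece thus extends over all later pieces. By induction, in these degrees the sequences \eqref{eq:les} of the filtration are short exact, and the classes above give a basis on each finite initial union. The group $H_q^\BM(\cZ_\con)$ is the inverse limit over these unions. The theorem follows.
\end{proof}

\subsection{Disconnected Cycles}

\subsubsection{}\label{prop:free}
Addition of cycles makes $\cH$ a graded commutative and cocommutative bialgebra. It is conilpotent, because total multiplicity is bounded on compact sets \cite[\S3.1]{KT}. Let $\fm$ be its augmentation ideal. For $n=4$, the injectivity below is proved in \cite[\S8.1]{KT}, and the surjectivity in degrees $0,1,2$ in \cite[\S8.3]{KT}. We adapt the first argument so that it gives both.

\begin{proposition}
Restriction induces an isomorphism $\fm/\fm^2\cong H_c^*(\cZ_\con)$. Consequently, $\cH$ is the free graded commutative algebra on its primitive elements, and these map isomorphically onto $H^*_c(\cZ_\con)$.
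\end{proposition}

\begin{proof}
Let $U^k$ be the open locus of cycles whose support has at least $k$ connected components. Put $C^k=U^k\setminus U^{k+1}$, so that $C^1=\cZ_\con$. Addition
\[
 \Sigma:\cZ(X\sqcup X/B)\to\cZ(X/B)
\]
is proper, preserves total multiplicity, and satisfies $\Sigma^{-1}(U^k)\subseteq U^k$. Pullback therefore defines an endomorphism $\Psi$ of all the groups $H_c^*(U^k)$ and $H_c^*(C^k)$, compatible with localization. On $\cH$, it is the coproduct followed by the product. So it acts by $2$ on $\fm/\fm^2$.

We claim that $\Psi=2^k$ on $H_c^*(C^k)$. By (P2), take a class $x$ whose support injects into $B$. After shrinking $B$ and $X$, there is a $k$-sheeted covering $\widetilde B\to B$ and a map $X\to\widetilde B$ which separates the components of these cycles. Let $B'\to B$ be the $2^k$-sheeted covering of maps from the fibers of $\widetilde B$ to $\{1,2\}$. The lift of $x$ to $B'$ pushes forward to $2^kx$. Through the tautological open embedding $X_{B'}\subseteq(X\sqcup X)_{B'}$, it also pushes forward to $\Psi x$. The claim follows from \S\ref{sec:basechange}.

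Hence each class in $H_c^*(U^2)$ is killed by $\prod_{k=2}^N(\Psi-2^k)$ for some $N$. This polynomial does not vanish at $\Psi=2$. So the boundary map $H_c^*(C^1)\to H_c^{*+1}(U^2)$ is zero, and the image of $H_c^*(U^2)$ in $\fm/\fm^2$ is zero. Conversely, $\fm^2$ lies in the image of $H_c^*(U^2)$. The localization sequence gives the first statement, and the Milnor--Moore theorem \cite{MM} gives the second.
\end{proof}

\section{Numerical Consequences \& Applications}\label{sec:applications}

\subsection{The Universal Formula}

\subsubsection{}
\begin{proof}[Proof of Theorem~\ref{thm:application}]
Let the $x_i$ be the classes of Theorem~\ref{thm:main} of nonnegative degree, pushed forward to $\cZ$. Only finitely many of them are nonzero on any given problem. By Proposition~\ref{prop:free}, there is a dual basis $x_i^*$ of the primitive elements of nonnegative degree.

The series $y=\sum_{\beta,I}(X,\beta;\gamma_I)Q^\beta s^I$ is group-like, because curve classes and primary insertions are additive in the cycle \cite[\S3.5]{KT}. Its coefficients have nonnegative degree. So the coefficients of $\log y$ are primitive and of nonnegative degree. Each $x_i$ kills $1$ and $\fm^2$, so $\langle x_i,\log y\rangle=\langle x_i,y\rangle=Z_{x_i}(X)$. Therefore
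\[
 y=\exp\Big(\sum_iZ_{x_i}(X)\,x_i^*\Big),
\]
and we may take $F_\Theta(u)=\big\langle\Theta,\exp\sum_iu_ix_i^*\big\rangle$.
\end{proof}

\subsubsection{}
For $r$ distinct multiplicities, \eqref{eq:hilbert} gives the following numbers of independent genus zero classes in degree zero.
\[
\begin{array}{c|ccccc}
 &r=1&r=2&r=3&r=4&r=5\\ \hline
 n=4&1&1&&&\\
 n=5&4&4&3&&\\
 n=6&6&13&19&16&\\
 n=7&14&35&81&136&125
\end{array}
\]
For example, take $n=6$ and $r=3$. There are three chains, each with seven decorations of degree one. They share the divisor on which the three curves pass through one point. This gives two relations and leaves $19$ classes.

\subsection{CY4-folds}

\subsubsection{}
\begin{corollary}
The classes $p_m$ of Theorem~\ref{thm:KT} are a basis of $H_c^2(\cZ_\con/\CY_4)$. The classes $r_m$, $e_m$, and $\ell^\con_{d_1,d_2}$ with $d_1\leq d_2$ are a basis of $H_c^0(\cZ_\con/\CY_4)$.
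\end{corollary}

\begin{proof}
By \cite[\S8.3]{KT}, the listed classes of total multiplicity at most $N$ span the group of the open locus $|\m|\leq N$. By the proof of Theorem~\ref{thm:main}, this group injects into $H_c^q(\cZ_\con)$. Its dimension is the number of those classes, because $\mathsf T_1^0$, $\mathsf T_1^1$, and $\mathsf T_2^0$ are trivial representations of dimension one.
\end{proof}

\subsubsection{}
Karpov \cite{Kar} constructs virtual classes for stable pairs on families of CY $4$-folds. Let $L_k$ be the coefficient of charge $k$ in the convolution logarithm of the resulting theory. It has degree $2k$ and vanishes on $\fm^2$ \cite[\S3.5]{KT}. The correspondence of \cite{KT} identifies $L_1$ and $L_0$. The next coefficient is zero on a single projective $4$-fold for degree reasons, but is defined on all families. Proposition~\ref{prop:free} and Theorem~\ref{thm:main} give the following.

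\begin{corollary}
The connected stable pair theory $L_{-1}$ is a unique linear combination of the GW graph classes of Theorem~\ref{thm:main} with $n=4$ and $q=-2$. These graphs have genus at most two and at most three vertices, and the coefficients are the same for all families of CY $4$-folds.
\end{corollary}

\end{document}
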